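# The $t^{-2/3}$ Relaxation in a Short Range Correlated Random Potential, at Finite Dimension and Polynomial Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the noiseless gradient descent of a particle in an $N$-dimensional gaussian potential with exponential correlator. Numerical and geometrical arguments suggest that, for $N=\infty$, the energy approaches its threshold like $t^{-2/3}$. We prove this law at finite $N$, sample by sample, with matching upper and lower bounds, for all times up to a fixed power of $N$. In the same window the hessian has of order $N/t$ negative eigenvalues, and the squared distance to the starting point grows at least logarithmically. The proof uses neither an aging ansatz nor a comparison with the mean-field solution.

## I. Introduction

Mean-field glasses quenched to low temperature drift towards a threshold energy at which the landscape is marginally stable. This was found for the spherical $p$-spin model [1], and then for a particle in a random potential [2,3]. Kurchan and Laloux [4] interpreted the zero temperature case geometrically: at large but finite $N$, the system visits regions with fewer and fewer unstable directions, and the time needed to exhaust them diverges with $N$.

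Thalmann [5] applied this picture to the exponentially correlated potential, whose hessian spectrum is fixed by the local energy. From a numerical integration of the mean-field equations and from scaling arguments, he proposed that the excess energy decays like $t^{-2/3}$ and the number of downhill directions like $N/t$. The same exponent is found in pure $p$-spin models, by a heuristic argument and by accurate numerics [6,7].

The published rigorous results are weaker. The mean-field equations of spherical models are established on bounded time intervals [8]. The threshold is the best energy accessible to Lipschitz algorithms [9,10]. The closest result is that of Sellke [11], who proves that the Langevin dynamics of pure $p$-spin models reaches the threshold in the low temperature limit. It gives no relaxation exponent and leaves the noiseless flow open.

Even a complete solution of the mean-field equations would say little about finite $N$. Let $-S(t)$ be the lower edge of the hessian spectrum. A finite size fluctuation may be amplified by $\exp\int S\sim\exp(Ct^{1/3})$, which exceeds every power of $N$ once $t\gg(\ln N)^3$. General error bounds for mean-field descriptions indeed stop at logarithmic times [12]. Polynomial times have been reached for quadratic landscapes [13,14] and for iterations whose errors can be kept from growing [15].

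In this paper we establish the $t^{-2/3}$ law up to a time $N^a$. Section II states the result. In Section III we enclose the actual trajectory in a subspace of small dimension, on which the potential has an explicit form. Section IV describes the motion transverse to a part of this subspace. The upper and lower bounds follow in Sections V and VI.

Several tools are borrowed. Conditioning on successive gradients goes back to Bolthausen [16], and is applied to isotropic fields in [17]. The decomposition into orthogonal increments underlies [9,10]. Non-crossing diagrams and their Fock representation are standard in free probability [18], and our selection of times is a variant of Pliss's lemma [19].

## II. The relaxational dynamics at finite $N$

The potential $V$ is centred and gaussian, with covariance $N\exp(-|x-x'|^2/N)$. The particle obeys $\dot x=-\nabla V(x)$, with $x(0)=0$. In the variables $y=x/\sqrt N$ and $U=V/N$,
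$$\dot y=-\nabla U(y),\qquad \overline{U(y)U(y')}=N^{-1}e^{-|y-y'|^2}.\tag{2.1}$$
For a single sample, define
$$\mathcal E(t)=U(y_t),\qquad S(t)=2[\mathcal E(t)+2],\qquad b(t,s)=|y_t-y_s|^2,\qquad K=e^{-b},$$
and let $I(t)$ be the number of negative eigenvalues of $\nabla^2U(y_t)$. Since $\dot{\mathcal E}=-|\dot y|^2$, the function $S$ decreases, and
$$b(t,s)\le (t-s)\,[\mathcal E(s)-\mathcal E(t)],\qquad s\le t.\tag{2.2}$$

**Theorem.** *Let $a=10^{-3}$. There are absolute constants $c,C>0$ such that, for $N$ large and with probability at least $1-\exp(-N^{1/5})$, the following hold simultaneously for all $1\le t\le N^a$:*
$$c\,t^{-2/3}\le \mathcal E(t)+2\le C\,t^{-2/3},\tag{2.3}$$
$$c\,N/t\le I(t)\le C\,N/t,\tag{2.4}$$
$$b(t,0)\ge \tfrac23\ln t-C.\tag{2.5}$$

**Conventions.** The temperature is zero, and $T$ denotes an integer time horizon with $T_0\le T\le N^a+2$, where $T_0$ is a large absolute constant. The constants $c,C$ may change from line to line. We set
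$$\varepsilon=N^{-1/4}\le T^{-200},\qquad \zeta=e^{-T^3}.$$
A quantity is *negligible* if it is at most $e^{-cT^3}$. All amplification factors below are at most $e^{CT^2}$, and all scales with which errors are compared are at least $e^{-CT^2}$. Negligible terms can therefore be omitted.

Outside an event of probability $e^{-cN}$, one has $U(0)\le\frac12$ and (Appendix A)
$$\|\nabla^jU(y)\|\le\ln T\quad\text{for } 0\le j\le3,\quad |{\rm Re}\,y|\le 2T,\quad |{\rm Im}\,y|\le1.\tag{2.6}$$
We assume this from now on. It gives $S\le5$, and $|y_t|^2\le2T\ln T$ for $t\le T$.

## III. A small subspace containing the trajectory

**Coherent states.** Let $F$ be the bosonic Fock space over $\mathbb R^N$, and $F(\mathcal A)$ the Fock space over a subspace $\mathcal A$. Write $v^\dagger$ for the creation operator of a vector $v$. The unit vectors $\Phi(y)=e^{-|y|^2}e^{\sqrt2y^\dagger}|0\rangle$ satisfy $\langle\Phi(y),\Phi(y')\rangle=e^{-|y-y'|^2}$, and
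$$\langle v^\dagger\psi,\Phi(y)\rangle=\sqrt2\,(v\cdot y)\langle\psi,\Phi(y)\rangle,\qquad \partial_v\Phi=\sqrt2\,v^\dagger\Phi-2(v\cdot y)\Phi.\tag{3.1}$$
One has $|\partial_v\Phi|=\sqrt2|v|$, and the higher derivatives of $\Phi$ are bounded. If $m\in\mathcal A$ and $n\perp\mathcal A$, the projection of $\Phi(m+n)$ on $F(\mathcal A)$ is $e^{-|n|^2}\Phi(m)$.

The potential is $U(y)=N^{-1/2}G(\Phi(y))$, where $G$ is a white noise on $F$. We also introduce a uniform unit vector $\omega\in\mathbb R^N$, independent of $U$, and an auxiliary unit vector $\Omega$ orthogonal to $F$.

**Plans.** A *plan* is a deterministic orthonormal sequence $e_1,\dots,e_M$, where $e_j$ is a finite combination of coherent states in $F(\mathbb R^{j-1})$. One entry, the *seed*, is allowed to equal $\Omega$ instead.

A plan generates orthonormal directions $z_j=Z_j/|Z_j|$ as follows. Identify $\mathbb R^{j-1}$ with the span of $z_1,\dots,z_{j-1}$. The vector $Z_j$ is orthogonal to this span, and is defined by
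$$v\cdot Z_j=N^{-1/2}G(v^\dagger e_j)\quad\text{for all } v\perp z_1,\dots,z_{j-1}.$$
For the seed, $Z_j$ is the component of $\omega$ orthogonal to the same span.

Let $\mathcal H$ be the span of all the $z_j$, and $J$ the isometry $z_j\mapsto e_j$. On $\mathcal H$ define
$$U^*(y)=\sqrt2\,\langle\Phi(y),Jy\rangle.\tag{3.2}$$
Appendix A shows that, for a fixed plan with $M\le N^{1/8}$,
$$\|\nabla^j(U-U^*)\|\le\varepsilon\quad(0\le j\le2)\ \text{ on the ball of radius $T$ in }\mathcal H,\qquad |Z_{\rm seed}|\ge\tfrac12,\tag{3.3}$$
except with probability $\exp(-N^{1/4})$. The derivatives are taken within $\mathcal H$.

We shall also move the origin to $-\sigma\omega$, with $\sigma=e^{-k}$ and $k\le T^2$ a positive integer. The trajectory then starts at $y_0=\sigma\omega$, while $S$ and $b$ are unchanged. By stationarity the translated potential has the same law as $U$ and is independent of $\omega$, so (3.3) applies to it.

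**Rounds.** We now adapt a plan to the trajectory. Let $\mathcal H^i$ be the subspace available before round $i$, with $\mathcal H^0=\{0\}$, and write
$$y_t=m^i_t+n^i_t,\qquad m^i_t\in\mathcal H^i,\quad n^i_t\perp\mathcal H^i.$$
In round $i$, sample $m^i_t$ at $T^5$ equally spaced times of $[0,T]$. Round its coordinates in the basis $(z_j)$ to multiples of $e^{-2T^3}$, and call the resulting points $p_l$. Orthonormalise the $\Phi(p_l)$ against the previous entries, discard the dependent ones, and append the rest to the plan.

Then $\Phi(p_l)\in J\mathcal H^{i+1}$, and (3.1) gives $\nabla U(p_l)\in\mathcal H^{i+1}$. These properties extend to all $t\le T$:
$${\rm dist}\big(\Phi(m^i_t),J\mathcal H^{i+1}\big)\le\zeta,\qquad {\rm dist}\big(\nabla U(m^i_t),\mathcal H^{i+1}\big)\le\zeta.\tag{3.4}$$
Indeed, by (2.6) both functions of $t$ are analytic and bounded by $\ln T$ within distance $1/\ln T$ of $[0,T]$. On each interval of length $1/T$, interpolation through the $T^3$ sampled times has error at most $(\ln T)(\ln T/T)^{T^3}$. It amplifies the rounding errors by at most $2^{T^3}$.

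Projecting (2.1) and using (3.4), we get
$$|\dot n^{i+1}_t|\le(\ln T)\,|n^i_t|+\zeta.\tag{3.5}$$
Suppose that $y_0$ belongs to the current subspace, as it does from the start if $y_0=0$, and after the seed otherwise. Iterating (3.5), $k$ further rounds leave a remainder at most $T(T\ln T)^k/k!+\zeta Te^{T\ln T}$. We always finish with $T^4$ such rounds. Up to negligible terms, we then have
$$y_t\in\mathcal H,\qquad \Phi_t:=\Phi(y_t)\in J\mathcal H.\tag{3.6}$$

The plan so obtained depends on the disorder, but it belongs to a small deterministic family. We shall use at most $7T^{110}$ rounds, hence at most $7T^{115}$ points, each with at most $7T^{115}$ rounded coordinates. There are fewer than $\exp(T^{234})$ such plans. By a union bound, (3.3) holds for all of them, and for all $T$ and $\sigma$, with the probability required by the theorem. The arguments of Sections IV to VI are deterministic.

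## IV. The motion transverse to a known subspace

**The response function.** Define $r(t,u)$, for $t\ge u$, by $r(u,u)=1$ and
$$\partial_tr(t,u)=[S(t)-4]\,r(t,u)+4\int_u^t ds\,K(t,s)\,r(t,s)\,r(s,u).\tag{4.1}$$
This is the mean-field response equation, fed with the $S$ and $K$ of our sample. It serves only as an auxiliary kernel.

Its solution is $\exp\int_u^t(S-4)$ times the sum over non-crossing pairings of times in $[u,t]$, each arc carrying the weight $4K$. As $0<K\le1$,
$$r(t,u)\ge r(t,s)\,r(s,u),\qquad e^{-4(t-u)}\le r(t,u)\,e^{-\int_u^tS}\le r_0(t-u).\tag{4.2}$$
Here $r_0\le1$ is the solution for $S=0$ and $K=1$, namely the Laplace transform of the semicircle law on $[0,8]$. It obeys
$$2\int_0^\infty d\tau\, e^{-\theta\tau}r_0(\tau)=\frac{4}{4+\theta+\sqrt{8\theta+\theta^2}}\le\frac1{1+\sqrt{\theta/2}}.\tag{4.3}$$

**The amplification factor.** Set $k_0=r$ and
$$k_d(t,u)=2^d\!\int_{t>s_1>\dots>s_d>u}\! r(t,s_1)\cdots r(s_d,u)\ \Phi_{s_1}\otimes\cdots\otimes\Phi_{s_d}.$$
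Define $\Gamma(t,u)^2=\sum_d|k_d(t,u)|^2$ and $\Gamma(t)=\Gamma(t,0)$.

By (4.2) and (4.3), the total mass of the integral defining $k_d$ is at most
$$e^{\int_u^tS}\min\{1,(2T)^d/d!\}.\tag{4.4}$$
The masses with $d>T^2$ therefore sum to less than $r(t,u)$, and $\sum_d|k_d|\le CT\,\Gamma$. Appendix B proves that
$$r(t,u)\le\Gamma(t,u),\qquad\Gamma(t,s)\,\Gamma(s,u)\le\Gamma(t,u),\qquad\partial_t\ln\Gamma(t,u)\le S(t),\tag{4.5}$$
and that, for every $\ell\ge1$,
$$\ln\Gamma(t,u)\ge\int_u^tS-C\Big(\frac{t-u}{\ell}+\sqrt\ell+\ell^{3/2}[\mathcal E(u)-\mathcal E(t)]\Big).\tag{4.6}$$
When little energy is dissipated, $\Gamma$ thus grows at nearly the full rate $S$.

**The transverse equation.** Fix a round $i$. Let $\mathcal A=\mathcal H^{i+1}$, let $\mathcal B$ be its orthogonal complement in $\mathcal H$, and write $m=m^{i+1}$, $n=n^{i+1}$. We assume either that $y_0=0$ and there is no seed, or that the seed immediately follows round $i$.

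Let $Y_t=Jn_t$, so that $Y_0\in\mathbb R\Omega$. Let $\chi_t$ be the component of $\Phi_t$ orthogonal to $J\mathcal A$. By (3.4), $|\chi_t|\le\sqrt2|n^i_t|$.

Since $J\mathcal A\subset F(\mathcal A)$, equations (3.1) and (3.2) give, for $v\in\mathcal B$,
$$\partial_vU^*(y_t)=\sqrt2\langle\chi_t,Jv\rangle+2\langle v^\dagger\Phi_t,Y_t\rangle-2U^*(y_t)\,v\cdot n_t.$$
Introduce operators $A_t$ and $B_t$, with range in $J\mathcal B$, by
$$\langle Jv,A_t\xi\rangle=\langle v^\dagger\Phi_t,\xi\rangle,\qquad\langle Jv,B_t\xi\rangle=2^{-1/2}\langle\partial_v\Phi(y_t),\xi\rangle.$$
Then $\|B_t\|\le1$ and $A_t\Omega=0$. By (3.1),
$$A_t\chi_s=\sqrt2\,K(t,s)\,Y_s,\qquad A_t\xi=B_t\xi+\sqrt2\langle\Phi_t,\xi\rangle Y_t.\tag{4.7}$$
Using (3.6), the equation of motion becomes
$$\dot Y_t=(S-4)Y_t-\sqrt2\chi_t-2A_tY_t+\eta_t,\qquad|\eta_t|\le3\varepsilon|n^i_t|.\tag{4.8}$$
The error is a *relative* one. Indeed, by (3.4) the $\mathcal B$-components of $\nabla U$ and $\nabla U^*$ are both negligible at $m^i_t$, and (3.3) bounds the hessian of $U-U^*$ between $m^i_t$ and $y_t$.

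To solve (4.8), put $\tilde r(t,s)=r(t,s)\gamma(s)/\gamma(t)$ and define $\rho$ by
$$Y_t=\tilde r(t,0)Y_0-\sqrt2\int_0^tds\,\tilde r(t,s)\chi_s+\rho_t.\tag{4.9}$$
Choose $\gamma(0)=1$ and $\dot\gamma=2\sqrt2\,\gamma\langle\Phi_t,\rho_t\rangle$. This is a linear Volterra equation for $\gamma$, whose solution stays positive as long as $\rho$ stays bounded.

The kernel $\tilde r$ solves (4.1) with $S$ replaced by $S-\dot\gamma/\gamma$. Inserting (4.9) in the term $A_tY_t$ and using (4.7), we find
$$\dot Y_t=(S-4-\dot\gamma/\gamma)Y_t+4\int_0^tds\,K(t,s)\tilde r(t,s)Y_s-\sqrt2\chi_t-2B_t\rho_t+\eta_t.$$
The Green function of this linear equation is $\tilde r$. Comparison with (4.9) yields
$$\rho_t=\int_0^tds\,\tilde r(t,s)\,[\eta_s-2B_s\rho_s].\tag{4.10}$$

## V. The downhill directions keep the particle moving

We prove here the upper bound in (2.3). Take a large constant $\Lambda\ge5T_0^{2/3}$. Suppose there is a first positive integer $T\le N^a+2$ such that
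$$S(T)>S_*:=\Lambda T^{-2/3}.$$
Then $T>T_0$ and $T^{-2/3}\le S_*\le5$. By monotonicity,
$$S\ge S_*\ \text{on }[0,T],\qquad S(t)\le2\Lambda t^{-2/3}\ \text{on }[1,T],\qquad S\le4S_*\ \text{on }[T/2,T].\tag{5.1}$$
In this section $c$, $C$ and $T_0$ do not depend on $\Lambda$.

Call a time $t_1\in[3T/4,T]$ *expanding* if
$$\Gamma(u)\le\Gamma(t_1)\exp\Big(-\tfrac34\int_{\max(u,T/2)}^{t_1}S\Big)\quad\text{for all }u\le t_1.\tag{5.2}$$
We shall show that expanding times have total length at least $T/32$, and that each of them satisfies
$$b(t_1,t_1-4/S_*)\ge c\sqrt{S_*}.\tag{5.3}$$
This is the step size predicted in [5].

These two facts give the bound. By (2.2) and (5.3), the energy drops by at least $cS_*^{3/2}$ during $[t_1-4/S_*,t_1]\subset[T/2,T]$. Integrating over the expanding times,
$$c\,TS_*^{3/2}\le\frac4{S_*}[\mathcal E(T/2)-\mathcal E(T)]\le8.$$
This is impossible for large $\Lambda$, because $TS_*^{3/2}=\Lambda^{3/2}$. Hence $S(t)\le2\Lambda t^{-2/3}$ for $1\le t\le N^a+2$.

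**Expanding times are frequent.** Apply (4.6) on any part of a dyadic interval $[t,2t]$ with $t\ge1$, taking $\ell=\max(1,\Lambda^{-2/5}t^{2/3})$. By (5.1), the subtracted term is at most $C\Lambda^{2/5}t^{1/3}$. An initial interval of bounded length costs a constant. Multiplying these estimates with (4.5), we obtain for all $u\le T$
$$\ln\frac{\Gamma(T)}{\Gamma(u)}\ge\int_u^TS-C\Lambda^{2/5}T^{1/3}.$$

The expanding times are the record times, within $[3T/4,T]$, of
$$X(u)=\ln\Gamma(u)-\tfrac34\int_{T/2}^{\max(u,T/2)}S.$$
For $\Lambda$ large,
$$X(T)-\max_{u\le3T/4}X(u)\ge S_*T/16-C\Lambda^{2/5}T^{1/3}\ge S_*T/32.$$
Moreover $\dot X\le S/4\le S_*$ on $[T/2,T]$. The record times therefore have length at least $T/32$.

**Choice of the origin.** Fix an expanding time $t_1$ and a small absolute constant $\beta$. As $1\le\Gamma(t_1)\le e^{5T}$, one of the allowed values of $\sigma$ gives
$$\alpha:=\sigma\Gamma(t_1)\in[\beta S_*^{1/4}/e,\ \beta S_*^{1/4}].$$
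Set $g(t)=\sigma\Gamma(t)$, and define $t_0\ge T/2$ by $\int_{t_0}^{t_1}S=8\ln T$. By (4.5) and (5.2),
$$g\le\alpha T^{-6}\ \text{on }[0,t_0],\qquad \alpha e^{-\int_t^{t_1}S}\le g(t)\le\bar g(t):=\alpha e^{-\frac34\int_t^{t_1}S}\ \text{on }[t_0,t_1].\tag{5.4}$$
Also $r(t,s)\le\Gamma(t,s)\le g(t)/g(s)$.

We now find a round $i$ such that
$$g(t)/3\le|n_t|\le2g(t),\qquad t\le t_1.\tag{5.5}$$
This implies (5.3). Indeed $|n_{t_1}|\ge\alpha/3$, while $|n_{t_1-4/S_*}|\le2e^{-3}\alpha<\alpha/6$, and $n_t$ is a fixed orthogonal projection of $y_t$.

**Choice of the round.** Move the origin to $-\sigma\omega$ and perform rounds without a seed. Each term of
$$\sum_{k=0}^{T-1}\ln\Big(\zeta^2+\int_k^{k+1}|n^i_t|^2dt\Big)$$
decreases with $i$, and the sum varies by at most $3T^4$. For some $i\le6T^{110}$, it decreases by at most $\ln(1+T^{-106})$ in round $i$. Since $|n^i|^2=|n|^2+|m-m^i|^2$, we then have, for every $k$,
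$$\int_k^{k+1}|m_t-m^i_t|^2dt\le T^{-106}\Big(\zeta^2+\int_k^{k+1}|n_t|^2dt\Big).\tag{5.6}$$
Insert the seed after this round and finish the plan. By (3.3), $\sigma/2\le|Y_0|\le\sigma$.

Split $\chi_t=\chi^\perp_t+f_t$, where $\chi_t^\perp$ is the component of $\Phi_t$ orthogonal to $F(\mathcal A)$. With $P(t,s)=n_t\cdot n_s$,
$$\langle\chi^\perp_t,\chi^\perp_s\rangle=K(t,s)\big(1-e^{-2P(t,s)}\big),\qquad|f_t|\le\sqrt2\,|m_t-m^i_t|.\tag{5.7}$$
Gronwall's inequality, with (3.5) and (5.6), gives $|n_t|\le2T(|n_k|+2\zeta)$ on $[k,k+1]$. Consequently
$$\int_k^{k+1}(|\eta_t|+|f_t|)\,dt\le CT^{-52}|n_k|.$$

We argue by continuity. Assume that on some interval $[0,t']\subset[0,t_1]$
$$|n_t|\le2g(t),\qquad|\rho_t|\le T^{-20}g(t).\tag{5.8}$$
These bounds hold at $t=0$, and we shall improve both. They imply $\gamma=1+O(T^{-19})$. Since $g(t)\ge e^{-4}g(k)$ on $[k,k+1]$, they also imply
$$\int_0^{t'}dt\,(|\eta_t|+|f_t|)/g(t)\le T^{-50}.\tag{5.9}$$

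**The error grows no faster than $g$.** Define $B^0_t$ by $\langle Jv,B^0_t\xi\rangle=\langle v^\dagger\Phi(m_t),\xi\rangle$ for $v\in\mathcal B$. This is $B_t$ evaluated at $m_t$, so $\|B_t-B^0_t\|\le C|n_t|$.

The map $\psi\otimes v\mapsto v^\dagger\psi$ is an isometry from $F(\mathcal A)\otimes\mathcal B$ into $F$. Hence $B^0_t$ is a fixed operator of norm at most one into $F(\mathcal A)\otimes J\mathcal B$, followed by the scalar product of the first factor with $\Phi(m_t)$. By iteration, for any weight $\nu$,
$$\Big\|\int\nu(s_1,\dots,s_d)\,B^0_{s_1}\cdots B^0_{s_d}\Big\|\le\Big|\int\nu(s_1,\dots,s_d)\,\Phi(m_{s_1})\otimes\cdots\otimes\Phi(m_{s_d})\Big|.\tag{5.10}$$
For $s,s'\le t_0$, (5.4) and (5.8) give
$$\langle\Phi(m_s),\Phi(m_{s'})\rangle=K(s,s')\,e^{|n_s-n_{s'}|^2}\le K(s,s')\,e^{CT^{-12}}.$$

Expand (4.10) in powers of $B^0$. The kernel of order $d\le T^2$ has norm at most $C|k_d|$ by (5.10), and the higher orders are controlled by (4.4). The resummed kernel is thus at most $CTg(t)/g(s)$. It acts on $\eta-2(B-B^0)\rho$, so that, for times up to $t_0$,
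$$\sup\frac{|\rho|}g\le CT\Big(T^{-50}+T^{-5}\sup\frac{|\rho|}g\Big),\qquad\text{whence}\quad|\rho_t|\le CT^{-49}g(t).$$

For $t>t_0$, regard $\eta$ and the part $s\le t_0$ of (4.10) as a source. This source is at most $CT^{-48}\alpha$. By $\|B\|\le1$ and (4.4), the resummed kernel on $[t_0,t_1]$ is at most $CT^2\cdot T^8$. Integrating over time and using $g\ge\alpha T^{-8}$,
$$|\rho_t|\le CT^{-37}\alpha\le CT^{-29}g(t).$$
This improves the second bound of (5.8).

**The transverse component follows $g$.** Take scalar products in (4.9), and use (5.7)–(5.9):
$$P(t,u)=|Y_0|^2\tilde r(t,0)\tilde r(u,0)+4\iint ds\,ds'\,\tilde r(t,s)\tilde r(u,s')K(s,s')\,[P+Q](s,s')+\Delta(t,u).\tag{5.11}$$
Here $Q=\frac12(1-e^{-2P})-P$, and
$$|Q(s,s')|\le Cg(s)^2g(s')^2,\qquad|\Delta(t,u)|\le CT^{-20}g(t)g(u).$$

Iterate (5.11) and set $u=t$. The first term generates $|Y_0|^2\Gamma(t)^2/\gamma(t)^2$. Because $\tilde r$ and $K$ are positive, a source bounded by $\varphi(s)\varphi(s')$ generates at most $\mathcal I_d[\varphi]^2$ after $d\ge1$ integrations, where
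$$\mathcal I_d[\varphi]=C\Big|\int_0^tds\,\varphi(s)\,k_{d-1}(t,s)\otimes\Phi_s\Big|.$$
Minkowski's inequality and (4.5) give
$$\Big(\sum_d\mathcal I_d[\varphi]^2\Big)^{1/2}\le Cg(t)\int_0^t ds\,\varphi(s)/g(s).$$
Thus $\Delta$ contributes at most $CT^{-18}g(t)^2$.

For $Q$ we take $\varphi=g^2$ and split it at $t_0$. The early part contributes at most $CT^{-10}g(t)^2$. For the late part, (5.4) gives
$$e^{\int_s^tS}g(s)^2\le\bar g(t)^2e^{-S_*(t-s)/2}.$$
By (4.2) and (4.3), its $\mathcal I_d$ is at most $C(1+\sqrt{S_*}/2)^{-d}\,\bar g(t)^2$. Since $\bar g^2\le\alpha g$, the late part contributes at most
$$CS_*^{-1/2}\alpha^2g(t)^2\le C\beta^2g(t)^2.$$

Altogether,
$$|n_t|^2=\big[\,|Y_0|^2/\sigma^2+O(\beta^2+T^{-10})\,\big]\,g(t)^2.$$
For $\beta$ small, the bracket lies between $1/9$ and $2$. This closes the continuity argument and proves (5.5).

## VI. Few rounds cannot reach the threshold

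We now prove the lower bound. We keep $y_0=0$ and use $T^4$ rounds without a seed.

**The energy reached in $D$ rounds.** Fix $t\le T$. Put $h_j=\exp(-|n^j_t|^2)$, with $h_{-1}=0$, and $x_j=m^{j+1}_t-m^j_t$. The $h_j$ increase to $1$, and $|x_j|^2=\ln(h_{j+1}/h_j)$.

The vector $Jx_j$ lies in $F(\mathcal H^j)$, on which $\Phi_t$ has projection $h_j\Phi(m^j_t)$. For $j\ge1$ it is also orthogonal to $\Phi(m^{j-1}_t)$, by (3.4). Since $\langle\Phi(m^j_t),\Phi(m^{j-1}_t)\rangle=h_{j-1}/h_j$, we obtain for all $j\ge0$
$$\sqrt2\,|\langle\Phi_t,Jx_j\rangle|\le\sqrt{2|x_j|^2(h_j^2-h_{j-1}^2)}\le h_j\ln\frac{h_{j+1}}{h_j}+\frac{h_j^2-h_{j-1}^2}{2h_j}.$$
The first term is at most $h_{j+1}-h_j$. The second is at most $(h_j-h_{j-1})-\frac12(h_j-h_{j-1})^2$. Sum over $j$, apply the Cauchy–Schwarz inequality to the squares with $j\le D$, and use (3.3). For every $D\le T$,
$$\mathcal E(t)+2\ \ge\ e^{-b(t,0)}+\frac{\exp(-2|n^D_t|^2)}{2(D+1)}-2\varepsilon.\tag{6.1}$$
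With the upper bound of Section V, this already gives (2.5).

**The number of rounds needed to follow the particle.** Let $\theta=T^{-2/3}$ and $S_+=\max(S,0)$, and introduce
$$w(t)=\exp\Big(-\int_0^t(S_++2\theta)\Big),\qquad\|n\|^2=\int_0^Tdt\,w(t)^2|n_t|^2.$$
We claim that
$$\|n^i\|\le a_i:=T^2(1-\sqrt\theta/6)^i,\qquad i\le T.\tag{6.2}$$

This is clear for $i=0$. Assume it for $i$. The times at which $w<T^{-3}a_i$ contribute at most $T^{-3/2}a_i$ to $\|n^{i+1}\|$. We therefore restrict all norms to the initial interval on which $w\ge T^{-3}a_i$.

As long as $|\rho|\le\theta/3$, we have $|\dot\gamma/\gamma|\le\theta$, and (4.2) gives
$$w(t)\,\tilde r(t,s)/w(s)\le\kappa(t-s),\qquad\kappa(\tau)=e^{-\theta\tau}r_0(\tau).$$
By (4.3), $2\int\kappa\le1-\sqrt\theta/3$ and $\int\kappa^2\le1$. Applied to (4.10), Young's inequality and then the Cauchy–Schwarz inequality give
$$\|\rho\|\le C\varepsilon\theta^{-1/2}a_i,\qquad w(t)|\rho_t|\le C\varepsilon\theta^{-1/2}a_i.$$
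Hence $|\rho_t|\le CT^4\varepsilon<\theta/3$, and these estimates persist on the whole interval.

Now (4.9), with $Y_0=0$ and $|\chi|\le\sqrt2|n^i|$, yields
$$\|n^{i+1}\|\le\big(1-\sqrt\theta/3+C\varepsilon\theta^{-1/2}+T^{-3/2}\big)a_i\le a_{i+1}.$$
This proves (6.2).

Choose
$$D=\Big\lceil6\theta^{-1/2}\Big(\int_0^TS_++2\theta T+2\ln T\Big)\Big\rceil.$$
Section V gives $\int_0^TS_+\le CT^{1/3}$, so that $D\le CT^{2/3}\le T$ for large $T$. By (6.2), $\|n^D\|\le w(T)$, and some $t\in[T-1,T]$ has $|n^D_t|\le1$. Monotonicity of the energy and (6.1) then give
$$\mathcal E(T-1)+2\ge c\,T^{-2/3}.$$
Monotonicity also covers bounded and non-integer times. This completes the proof of (2.3). The bounds (2.4) follow from it by Appendix C.

## VII. Conclusion

We have followed the noiseless descent of a single sample up to the time $N^a$, and obtained the following results.

*(1)* The excess energy is of order $t^{-2/3}$, which proves the exponent proposed in [5]. Letting $N\to\infty$ gives the same bounds in the mean-field limit. At finite $N$, the energy remains below $-2+CN^{-2a/3}$ at all times after $N^a$.

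*(2)* The number of downhill directions is of order $N/t$. The time needed to reach a region of bounded index, whose divergence was argued in [4], is therefore at least $N^a$.

*(3)* The memory $e^{-b(t,0)}$ of the starting point decays at least as fast as $t^{-2/3}$. This is compatible with the numerical exponent $1.10$ of [5].

The value of $a$ comes from a crude count of plans and has not been optimised. Extrapolating (2.4) suggests that the law lasts until $t$ is of order $N$, but we have not proved this. Our argument also leaves open the convergence of $t^{2/3}[\mathcal E(t)+2]$ in the mean-field limit, and a matching lower bound on the energy of the minimum where the particle finally stops.

## Appendix A: The gaussian estimates

We use the following consequence of Dudley's entropy bound and Borell's inequality [20]. Let a centred gaussian process be indexed by a subset of $\mathbb R^k$ of diameter at most $CT$. Suppose its variances are at most $C/N$, and its increments have variances at most $C|p-p'|^2/N$. Then, with probability at least $1-e^{-x}$, its absolute value is everywhere at most
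$$C\sqrt{(k\ln T+x)/N}.\tag{A1}$$

The potential extends to an entire function. For $|{\rm Im}\,y|\le1$, its derivatives along unit vectors satisfy these assumptions with $k\le CN$. Taking $x=N$ gives (2.6). The bound on $U(0)$ is immediate, since its variance is $1/N$.

To prove (3.3), fix a plan and condition on $\omega$. Step $j$, if it is not the seed, reveals $G$ on the subspace $\{v^\dagger e_j:\ v\perp z_1,\dots,z_{j-1}\}$. This subspace is determined by the previous steps. It is orthogonal to those already revealed: for $i\le j$ the annihilation operator of $v$ kills $e_i$, so that
$$\langle v^\dagger e_j,v'^\dagger e_i\rangle=(v\cdot v')\,\delta_{ij}.$$
Given the past, $\sqrt NZ_j$ is therefore a standard gaussian vector in dimension $N-j+1$.

By (3.1), the conditional mean of $U(y)$ after the last step is
$$\sqrt2\sum_j|Z_j|\,(z_j\cdot y)\,\langle e_j,\Phi(y)\rangle,$$
to which the seed does not contribute. Except with probability $e^{-2N^{1/4}}$, all the other $|Z_j|$ equal $1+O(N^{-3/8})$. On the ball of radius $T$, this mean then differs from $U^*$ by at most $CTN^{-3/8}$, and so do its first two derivatives.

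The remainder is conditionally gaussian and centred, with covariance dominated by that of $U$. Apply (A1) on $\mathcal H$, with $k\le3M$ and $x=2N^{1/4}$. The remainder and its first two derivatives are then at most $CN^{-3/8}$.

Finally, the directions preceding the seed are independent of $\omega$ and number at most $N^{1/8}$. Hence $|Z_{\rm seed}|\ge\frac12$, except with probability $e^{-cN}$.

## Appendix B: The growth of $\Gamma$

The inequality $r\le\Gamma$ is the term $d=0$. For the second inequality of (4.5), split the integral defining $k_d(t,u)$ according to the number $j$ of times lying above $s$, and apply (4.2) to the factor that straddles $s$. All scalar products of the $\Phi$'s are positive, so cross terms may be dropped:
$$|k_d(t,u)|^2\ge\sum_{j=0}^d|k_j(t,s)|^2\,|k_{d-j}(s,u)|^2.$$
Summing over $d$ gives the claim.

Let $\Psi=\bigoplus_dk_d(t,u)$, so that $|\Psi|=\Gamma(t,u)$, and let $L_t$ be the isometry $\xi\mapsto\Phi_t\otimes\xi$. Differentiating
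$$k_d(t,u)=2\int_u^tds\,r(t,s)\,\Phi_s\otimes k_{d-1}(s,u)$$
with the help of (4.1), we get
$$\partial_t\Psi=(S-4+2L_t+2L_t^*)\Psi.\tag{B1}$$
This gives the last inequality of (4.5).

To prove (4.6), read the time-ordered solution of (B1) as an average over a random walk $H(s)$. The walk starts from $H(u)=0$ and jumps by $+1$ and by $-1$, each at rate $2$. An up-step at time $s$ puts $\Phi_s$ on top of a stack. A down-step at time $s'$ removes the top entry $\Phi_s$ and produces the factor $K(s',s)$. Walks that become negative before $t$ have weight zero. Then $e^{-\int_u^tS}\Psi$ is the average of the product of these factors times the tensor product left on the stack.

Let $q=\lceil\sqrt\ell\rceil$, and impose the following conditions, continuing the walk beyond $t$ if necessary.

- During the first $q$ units of time, it makes exactly $q$ up-steps and no down-step. This has probability at least $e^{-4q}$.
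- During the $k$-th subsequent block of length $\ell$, it stays in $[(k-1)q,(k+3)q]$ and ends in $[(k+1)q,(k+2)q]$.

Given the previous conditions, each block succeeds with probability at least $c$. This follows from the invariance principle for large $\ell$, and is immediate for bounded $\ell$. The conditions needed to cover $[u,t]$ thus hold with probability at least $\exp[-C((t-u)/\ell+\sqrt\ell)]$.

On this event $H\ge0$, and level $j$ is visited only within a time $C\ell$ of $u+j\ell/q$. Put $u_j=\min(t,u+j\ell/q)$, and take the scalar product of $\Psi$ with
$$\bigoplus_{d\le d_{\max}}\Phi_{u_d}\otimes\cdots\otimes\Phi_{u_1},\qquad d_{\max}=\big\lceil Cq\,[1+(t-u)/\ell]\big\rceil.$$
This test vector has norm $\sqrt{d_{\max}+1}$.

Every walk contributes a non-negative amount. A walk in our event contributes $\exp(-\sum b(s,s'))$. The sum runs over the arcs, and over the pairs formed by $u_j$ and the time of the $j$-th stack entry.

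Each of these pairs has $|s-s'|\le C\ell$. A given time is straddled by at most two pairs per level, and only $Cq$ levels are concerned. By (2.2),
$$\sum b(s,s')\le C\ell q\,[\mathcal E(u)-\mathcal E(t)].$$
Together with the probability of the event and the norm of the test vector, this proves (4.6).

## Appendix C: The spectrum of the hessian

At a fixed point $y$, differentiation of the covariance shows that $W=\nabla^2U+2U\cdot\mathbb 1$ has
$$\overline{W_{ij}W_{kl}}=\frac4N(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).$$
It is therefore a GOE matrix, whose limiting spectrum is the semicircle on $[-4,4]$, as found in [5]. We need this uniformly along the trajectory.

The mean spectral distribution function of $W$ is within $O(N^{-1/4})$ of the semicircular one [21]. If $\varphi$ has Lipschitz constant $1/\delta$, then $N^{-1}{\rm Tr}\,\varphi(W)$ deviates from its mean by more than $\delta$ with probability at most $2e^{-cN^2\delta^4}$ [22].

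Take $\delta=N^{-1/5}$, and apply this to smoothed step functions with thresholds spaced by $\delta$. A net of mesh $1/N$ in the ball of radius $T$ has at most $e^{CN\ln N}$ points, so a union bound applies. The third-derivative bound in (2.6) extends the estimate to the whole ball.

Since $\nabla^2U(y_t)=W+(4-S(t))\mathbb 1$, we obtain
$$\frac{I(t)}N=\frac1{8\pi}\int_0^{S(t)}d\lambda\,\sqrt{\lambda(8-\lambda)}+O(N^{-1/5}).$$
For $0<S\le5$ the integral is of order $S^{3/2}$, that is, of order $1/t$ by (2.3). The error is much smaller for $t\le N^a$, which proves (2.4).

## References

[1] L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. **71**, 173 (1993).

[2] S. Franz and M. Mézard, Europhys. Lett. **26**, 209 (1994).

[3] L. F. Cugliandolo and P. Le Doussal, Phys. Rev. E **53**, 1525 (1996).

[4] J. Kurchan and L. Laloux, J. Phys. A **29**, 1929 (1996).

[5] F. Thalmann, arXiv:cond-mat/0005161.

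[6] G. Folena, A. Manacorda and F. Zamponi, arXiv:2202.02413.

[7] J. Lang, V. Citro, L. Leuzzi and F. Ricci-Tersenghi, arXiv:2604.06309.

[8] G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields **136**, 619 (2006).

[9] E. Subag, arXiv:1812.04588.

[10] B. Huang and M. Sellke, arXiv:2110.07847.

[11] M. Sellke, arXiv:2305.07956.

[12] M. Celentano, C. Cheng, A. Pananjady and K. A. Verchand, arXiv:2507.19611.

[13] Y. V. Fyodorov, A. Perret and G. Schehr, arXiv:1507.08520.

[14] Y. Chen, G. Giapitzakis and Y. Shen, arXiv:2612.23526.

[15] G. Li and Y. Wei, arXiv:2208.03313.

[16] E. Bolthausen, Commun. Math. Phys. **325**, 333 (2014).

[17] F. Benning, arXiv:2507.16315.

[18] A. Nica and R. Speicher, *Lectures on the Combinatorics of Free Probability* (Cambridge University Press, 2006).

[19] V. A. Pliss, Differ. Uravn. **8**, 268 (1972).

[20] R. J. Adler and J. E. Taylor, *Random Fields and Geometry* (Springer, 2007).

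[21] Z. D. Bai, Ann. Probab. **21**, 625 (1993).

[22] A. Guionnet and O. Zeitouni, Electron. Commun. Probab. **5**, 119 (2000).
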